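\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\PA}{\mathsf{PA}}
\newcommand{\ID}{\mathsf{I}\Delta_0}
\newcommand{\ACA}{\mathsf{ACA}_0}
\newcommand{\WKL}{\mathsf{WKL}_0}
\newcommand{\Ztwo}{\mathsf{Z}_2}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\STP}{\mathsf{STP}}
\newcommand{\ENS}{\mathsf{ENS}_0}
\newcommand{\epast}{\mathsf{E\mbox{-}PA}^{\omega*}_{\mathrm{st}}}
\newcommand{\Cod}{\mathrm{Cod}}
\newcommand{\SSy}{\mathrm{SSy}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Op}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title{Standard parts in nonstandard arithmetic:\\ a solution of Scott's problem}
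\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove in $\ZFC$ that every Scott set is the standard system of a model of Peano arithmetic if and only if the continuum hypothesis holds. This settles a problem going back to Scott's work of 1962. The counterexample is a $\sigma$-compact set of reals which is a $\beta$-model of full second-order arithmetic. If the continuum hypothesis fails, it is not the standard system of any model of $\ID$, and it is never the standard system of a Borel model of $\PA$. With no assumption on the continuum, we also obtain a model of $\ACA$ which is not the standard part of any model of nonstandard arithmetic in finite types with the standard part principle.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we ask which universes of standard sets can occur as the standard part of a model of nonstandard arithmetic. We show that the expected answer is correct precisely when the continuum hypothesis $\CH$ holds.

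There are two ways of saying that nonstandard methods add nothing to standard mathematics. The first is syntactic: nonstandard proofs can be rewritten as standard ones. Van den Berg, Briseid and Safarik \cite{BBS} established this for arithmetic in all finite types by means of a functional interpretation. The second is semantic: a given standard universe can be enlarged by nonstandard elements while its standard part stays the same. This becomes delicate once we require \emph{standard parts}, meaning that every internal set of numbers agrees with some standard set on the standard numbers. For countable universes the matter is well understood, through the work of Scott \cite{Scott}, Tanaka \cite{Tanaka} and Keisler \cite{Keisler}, and the essential requirement is weak K\"onig's lemma.

For uncountable universes it is an old problem in the model theory of arithmetic. The \emph{standard system} of a nonstandard model of $\PA$ consists of the traces on $\omega$ of its definable sets. Every standard system is a \emph{Scott set}, that is, an $\omega$-model of $\WKL$, and Scott proved that every countable Scott set is a standard system. \emph{Scott's problem} asks whether every Scott set is one (see \cite{KS}). Knight and Nadel \cite{KN} proved this for Scott sets of cardinality $\aleph_1$, so the answer is positive under $\CH$. Gitman \cite{Gitman} showed that, under the proper forcing axiom, it is positive for arithmetically closed Scott sets whose quotient modulo finite sets is a proper forcing notion. Enayat and Shelah \cite{ES} showed that this quotient need not be proper. Dolich, Knight, Lange and Marker \cite{DKLM} gave positive answers to the analogous questions for real closed fields and Presburger arithmetic. To our knowledge the problem itself has remained open when $\CH$ fails.

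We prove that the answer is negative \emph{whenever} $\CH$ fails. There are then counterexamples of every cardinality from $\aleph_2$ up to the continuum, so the theorem of Knight and Nadel is optimal. Assuming more comprehension does not help, because the counterexamples can be $\beta$-models of full second-order arithmetic $\Ztwo$. This is the amount of comprehension that countable saturation provides in the classical system of \cite{BBS}, as was shown in \cite{BBS2}.

The idea is as follows. Think of a set $F \subseteq \omega \times \omega$ as a sequence of columns. A model whose standard system contains $F$ continues this sequence to nonstandard indices $c$, and the standard part of the $c$th column lies in the standard system again. So $c$ behaves like an ultrafilter along which one can take limits without leaving the standard system. Enayat \cite{Enayat} constructed a family of size $\aleph_1$ that admits no such ultrafilter. That does not answer Scott's question, because $c$ only respects those relations between sets for which overspill reaches as far as $c$, and a model can keep passing to smaller $c$.

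We will construct matrices such that limits of any two of them are incompatible, unless one of the limits is defined with the help of the other matrix. Each limit is defined from finitely many matrices. A counting argument then shows that, for $\aleph_2$ matrices, passing to smaller and smaller $c$ cannot succeed.

Two ingredients are classical. The incompatibility comes from complementing a tail of a generic set, as in Feferman's proof that nonprincipal ultrafilters need not be definable \cite{Feferman}. The counting is in the style of Kuratowski's free set theorem \cite{Kuratowski}. What we add is the family of matrices and the way in which it interacts with overspill.

The paper is organized as follows. Section 2 fixes notation and states the results that we quote. Section 3 derives an obstruction to being a standard system, and Section 4 constructs Scott sets to which it applies. These two sections already solve Scott's problem. In Section 5 we arrange for full comprehension, and Section 6 contains the main theorem. Section 7 returns to the systems of \cite{BBS}, and Section 8 lists some open questions.

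\section{Formalities}

We work in $\ZFC$. Sets of numbers are identified with their characteristic functions, and tuples of numbers are coded by the usual pairing function. We write $\oplus$ for addition modulo $2$ and $\sd$ for symmetric difference.

\subsection{Cuts and coded sets}

\begin{dfn}
Let $M \models \ID$. A \emph{cut} of $M$ is a nonempty proper initial segment $I$ which is closed under successor, addition and multiplication. We write $c > I$ for $c \in M \setminus I$, and put
\[
\Cod(M/I) = \{\, Z \cap I : Z \subseteq M \text{ is $\Delta_0$-definable with parameters} \,\}.
\]
The \emph{standard system} of a nonstandard model $M$ is $\SSy(M) = \Cod(M/\omega)$.
\end{dfn}

If $M \models \PA$, then every bounded definable set is coded by an element of $M$. In that case it makes no difference whether we allow arbitrary formulas, here or in the next lemma. Note that $M \setminus I$ has no least element.

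\begin{lemma}[Overspill]\label{overspill}
If a $\Delta_0$-formula $\theta(x)$ with parameters holds of every element of $I$, then it holds of some $c > I$.
\end{lemma}
\begin{proof}
Otherwise $\theta$ defines $I$, which contradicts $\Delta_0$-induction.
\end{proof}

\subsection{Scott sets}

A \emph{Scott set} is a nonempty set $\X \subseteq 2^\omega$ which is closed under join and Turing reducibility and contains a path through each infinite binary tree in $\X$. If $\X$ is nonempty and closed under join, Turing reducibility and the Turing jump, it is called \emph{arithmetically closed}. It is then a Scott set and an $\omega$-model of $\ACA$. If it is also closed under the hyperjump, then it is a $\beta$-model, which means that it is correct about $\Sigma^1_1$-statements \cite[Theorem VII.1.8]{Simpson}.

\begin{thm}[Scott \cite{Scott}; Knight and Nadel \cite{KN}]\label{KN}
Every Scott set of cardinality at most $\aleph_1$ is the standard system of a model of $\PA$.
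\end{thm}

\subsection{Operations and Baire category}

Our reference for descriptive set theory is \cite{Kechris}. The \emph{$C$-sets} of a Polish space form the least $\sigma$-algebra that contains the open sets and is closed under the Suslin operation. They include the analytic sets and have the Baire property, and the $C$-measurable maps are closed under composition \cite[Section 29.D]{Kechris}.

\begin{dfn}
An \emph{$n$-ary operation}, for $n \geq 0$, is a $C$-measurable map $(2^\omega)^n \to 2^\omega$. The \emph{basic operations} are the constant $\emptyset$, the join, the Turing jump, the hyperjump, and the Turing functionals (given the value $\emptyset$ wherever they fail to compute a set). A \emph{clone} is a set of operations which contains the basic operations and the projections, and is closed under composition and the addition of dummy variables.
\end{dfn}

Readers who only want the solution of Scott's problem can leave out the hyperjump, use Borel operations throughout, and skip Section 5.

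We will use the Kuratowski--Ulam theorem, the fact that a Baire measurable map between Polish spaces is continuous on a comeagre set, and the following result. For a set $V$, let $(V)^n$ be the set of $n$-tuples of distinct elements of $V$.

\begin{thm}[Mycielski \cite{Mycielski}]\label{mycielski}
Let $G$ be a nonempty Polish space without isolated points, and let $R_n \subseteq G^n$ be comeagre for each $n \geq 1$. Then there is a dense set $V \subseteq G$, which is a countable union of Cantor sets, such that $(V)^n \subseteq R_n$ for all $n \geq 1$.
\end{thm}

\section{Overspill and standard parts}

In this section we isolate a combinatorial property which prevents a model $(I,\X)$ of $\ACA$ from being a standard part. For Scott's problem only the case $I = \omega$ matters. The general case has the same proof and will be used in Section 7.

\subsection{Limits of matrices}

A \emph{matrix} is a subset $F$ of $I \times I$. Its $t$th \emph{row} is $\{n : F(t,n) = 1\}$.

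\begin{dfn}
A \emph{link} between matrices $F$ and $F'$ is a triple $(t,m,e)$, with $t,m \in I$ and $e \in \{0,1\}$, such that
\[
F(t,n) \oplus F'(t,n) = e \qquad \text{for all } n \in I \text{ with } n \geq m.
\]
A pair $(Y,Y')$ of subsets of $I$ \emph{respects} $(F,F')$ if $Y(t) \oplus Y'(t) = e$ for every link $(t,m,e)$ between $F$ and $F'$.
\end{dfn}

Thus a link records that the $t$th rows are eventually equal or eventually complementary. Overspill shows that nonstandard columns respect this information.

\begin{lemma}\label{columns}
Let $I$ be a cut of $M \models \ID$, and suppose that $(I,\X) \models \ACA$, where $\X = \Cod(M/I)$. Let $F,F' \in \X$ be the traces on $I$ of $\Delta_0$-formulas $\varphi(t,n)$ and $\varphi'(t,n)$ with parameters. For $c > I$ put
\[
Y^c = \{t \in I : M \models \varphi(t,c)\}, \qquad Y'^c = \{t \in I : M \models \varphi'(t,c)\}.
\]
Then $Y^c, Y'^c \in \X$, and there is $d > I$ such that $(Y^c,Y'^c)$ respects $(F,F')$ whenever $I < c \leq d$.
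\end{lemma}
\begin{proof}
The first claim holds by the definition of $\Cod(M/I)$. The set of links is arithmetical in $F$ and $F'$, so it belongs to $\X$. Hence it is the trace on $I$ of a $\Delta_0$-formula $\lambda(t,m,e)$ with parameters. Identifying formulas with their truth values, let $\theta(x)$ be
\[
\forall t,m,n \leq x \ \forall e \leq 1 \ \big(\, \lambda(t,m,e) \land m \leq n \ \to\ \varphi(t,n) \oplus \varphi'(t,n) = e \,\big).
\]
This holds for every $x \in I$, so by Lemma \ref{overspill} it holds for some $d > I$. If $I < c \leq d$ and $(t,m,e)$ is a link, we may take $n = c$ in $\theta(d)$. This gives $Y^c(t) \oplus Y'^c(t) = e$.
\end{proof}

\subsection{Twisted families}

\begin{dfn}\label{twisted}
A \emph{twisted family} for $\X$, indexed by a set $V$, consists of matrices $F_v \in \X$ for $v \in V$ and sets $\X_a \subseteq \X$ for finite $a \subseteq V$, such that $\X = \bigcup_a \X_a$ and the following holds:
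\begin{itemize}
\item[$(\star)$] if $u \neq v$, $v \notin a$ and $u \notin b$, then no pair $(Y,Y') \in \X_a \times \X_b$ respects $(F_u,F_v)$.
\end{itemize}
\end{dfn}

In our examples $\X_a$ will consist of the sets that can be defined from the matrices $F_w$ with $w \in a$.

\begin{thm}[The obstruction]\label{obstruction}
Suppose that $(I,\X) \models \ACA$ and that $\X$ has a twisted family indexed by a set $V$ with $|V| \geq \aleph_2$. Then there is no model $M \models \ID$ having $I$ as a cut and satisfying $\Cod(M/I) = \X$.
\end{thm}
\begin{proof}
Suppose that $M$ is such a model. For every $v \in V$ fix a $\Delta_0$-formula with parameters whose trace is $F_v$, and define $Y_v^c \in \X$ from it as in Lemma \ref{columns}. For every $v \in V$ and $c > I$, choose a finite set $s(v,c) \subseteq V$ with $Y_v^c \in \X_{s(v,c)}$. By Lemma \ref{columns} and $(\star)$, for all $u \neq v$ there is $d_{uv} > I$ such that
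\begin{equation}\label{dependence}
I < c \leq d_{uv} \quad \Longrightarrow \quad v \in s(u,c) \ \text{ or } \ u \in s(v,c).
\end{equation}
Let $\kappa$ be the coinitiality of $M \setminus I$, that is, the least cardinality of a subset of $M \setminus I$ with no lower bound in $M \setminus I$. This is an infinite cardinal. We distinguish two cases.

\medskip\noindent
\emph{Case 1: $\kappa = \aleph_0$.} Let $(c_k)_{k<\omega}$ be coinitial in $M \setminus I$, and put $s(v) = \bigcup_k s(v,c_k)$, which is countable. Fix $U \subseteq V$ of cardinality $\aleph_1$. Since $|V| \geq \aleph_2$, we can choose
\[
v \in V \setminus \Big( U \cup \bigcup_{u \in U} s(u) \Big).
\]
Since $s(v)$ is countable, we can then choose $u \in U \setminus s(v)$. For some $k$ we have $c_k \leq d_{uv}$, and then (\ref{dependence}) fails for $c = c_k$.

\medskip\noindent
\emph{Case 2: $\kappa \geq \aleph_1$.} Fix a countably infinite set $U \subseteq V$. For every $v \in V \setminus U$ there is $d_v > I$ with $d_v \leq d_{uv}$ for all $u \in U$. We claim that there are $c > I$ and an uncountable set $W \subseteq V \setminus U$ such that $c \leq d_v$ for all $v \in W$.
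\begin{itemize}
\item If $\kappa = \aleph_1$, fix a coinitial set of size $\aleph_1$. Each $d_v$ lies above one of its elements. There are at least $\aleph_2$ indices $v$, so one element $c$ works for uncountably many of them.
\item If $\kappa \geq \aleph_2$, take any $W \subseteq V \setminus U$ of size $\aleph_1$, and let $c > I$ be a lower bound of $\{d_v : v \in W\}$.
\end{itemize}
This proves the claim. The set $\bigcup_{u \in U} s(u,c)$ is countable, so we can choose $v \in W$ outside it. The set $s(v,c)$ is finite, so we can then choose $u \in U \setminus s(v,c)$. As $c \leq d_v \leq d_{uv}$, this contradicts (\ref{dependence}).
\end{proof}

\section{A generic family of matrices}

We now construct twisted families on $\omega$. All the matrices will be obtained from a single matrix $A$ by deleting some rows and, in each remaining row, making a finite change and possibly taking the complement. The Scott set is generated by these altered copies; we do not add $A$ itself.

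\subsection{The construction}

Let $\D$ be the countable group of finite or cofinite subsets of $\omega$ under $\sd$. Give $\D \cup \{\bot\}$ the discrete topology, and put
\[
G = (\D \cup \{\bot\})^\omega, \qquad \Omega_n = 2^{\omega \times \omega} \times G^n .
\]
These are Polish spaces without isolated points. A basic open subset of $\Omega_n$ prescribes finitely many entries $A(t,k)$ and finitely many values $g_i(t)$ of a point $(A,g_1,\ldots,g_n)$.

\begin{dfn}
Let $A$ be a matrix with rows $A_t$, and let $g \in G$. The matrix $F[A,g]$ has as its $t$th row
\[
\begin{cases}
A_t \sd g(t) & \text{if } g(t) \in \D, \\
\emptyset & \text{if } g(t) = \bot.
\end{cases}
\]
For $x = (A,g_1,\ldots,g_n) \in \Omega_n$ and an $n$-ary operation $\tau$, we write
\[
F_i(x) = F[A,g_i], \qquad \tau(x) = \tau(F_1(x),\ldots,F_n(x)).
\]
\end{dfn}

The maps $F_i$ are continuous, so $x \mapsto \tau(x)$ is Baire measurable. The next lemma is the heart of the construction.

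\begin{lemma}\label{flip}
Let $i,j \leq n$ be distinct. Let $\tau$ and $\tau'$ be $n$-ary operations such that $\tau$ does not depend on its $j$th argument and $\tau'$ does not depend on its $i$th argument. Then
\[
E = \{\, x \in \Omega_n : (\tau(x),\tau'(x)) \text{ respects } (F_i(x),F_j(x)) \,\}
\]
is meagre.
\end{lemma}
\begin{proof}
The set $E$ has the Baire property. If it is not meagre, then it is comeagre in some nonempty basic open set $p$. Choose $t$ such that $p$ prescribes nothing about the row $A_t$ or about any of the values $g_l(t)$. Shrink $p$ by prescribing
\[
g_i(t) = g_j(t) = \emptyset, \qquad g_l(t) = \bot \ \text{ for } l \neq i,j .
\]
By Baire measurability we can shrink it further to a nonempty basic open set $q$ for which there are $y,y' \in \{0,1\}$ such that
\begin{equation}\label{decided}
\tau(x)(t) = y \quad \text{and} \quad \tau'(x)(t) = y'
\end{equation}
for comeagre many $x \in q$. For every $x \in q$, the triple $(t,0,0)$ is a link between $F_i(x)$ and $F_j(x)$. Since $E$ is comeagre in $q$, it follows that $y \oplus y' = 0$.

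Choose $m$ such that $q$ prescribes no entry $A(t,k)$ with $k \geq m$, and let $D = \{k : k \geq m\} \in \D$. Let $q'$ be the basic open set with the same prescriptions as $q$, except that $g_j(t) = D$. By the choice of $t$ we have $q' \subseteq p$. There are two homeomorphisms from $q$ onto $q'$:
\begin{itemize}
\item the map $\sigma$, which changes $g_j(t)$ from $\emptyset$ to $D$;
\item the map $\rho$, which changes $g_j(t)$ from $\emptyset$ to $D$ and also replaces $A_t$ by $A_t \sd D$.
\end{itemize}
The map $\sigma$ leaves $F_l$ unchanged for all $l \neq j$, so $\tau(\sigma x) = \tau(x)$. The map $\rho$ leaves $F_l$ unchanged for all $l \neq i$. Indeed, for $l = j$ the two changes cancel, and for $l \neq i,j$ the $t$th row of $F_l$ is empty. So $\tau'(\rho x) = \tau'(x)$.

Homeomorphisms preserve category. Using $\sigma$ for the first equation and $\rho$ for the second, we find that (\ref{decided}) also holds for comeagre many $x \in q'$. But for every $x \in q'$, the triple $(t,m,1)$ is a link between $F_i(x)$ and $F_j(x)$. Since $E$ is comeagre in $q'$, it follows that $y \oplus y' = 1$. This is a contradiction.
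\end{proof}

\subsection{The Scott sets}

Suppose that we are given a countable clone $\Op$, a matrix $A$ and a set $V \subseteq G$. For $v \in V$ write $F_v = F[A,v]$, and for $W \subseteq V$ put
\[
\X_W = \{\, \tau(F_{v_1},\ldots,F_{v_n}) : n \geq 0,\ \tau \in \Op \text{ is $n$-ary},\ (v_1,\ldots,v_n) \in (W)^n \,\}.
\]
This is the closure of $\{F_v : v \in W\}$ under $\Op$. In particular it is an arithmetically closed $\beta$-model, and it is the union of the sets $\X_a$ for finite $a \subseteq W$.

\begin{prop}\label{generic}
Let $\Op$ be a countable clone, and let $R_n \subseteq \Omega_n$ be comeagre for each $n \geq 0$. There are a matrix $A$ and a dense set $V \subseteq G$, which is a countable union of Cantor sets, with the following properties.
\begin{enumerate}
\item $(A,\bar v) \in R_n$ for all $n$ and all $\bar v \in (V)^n$.
\item For every $W \subseteq V$, the matrices $F_v$ with $v \in W$ and the sets $\X_a$ with $a \subseteq W$ finite form a twisted family for $\X_W$.
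\item $|\X_W| = |W| + \aleph_0$ for every $W \subseteq V$.
\item For every $n$-ary $\tau \in \Op$, the map $\bar v \mapsto \tau(F_{v_1},\ldots,F_{v_n})$ is continuous on $(V)^n$. Consequently $\X_V$ is $\sigma$-compact.
\end{enumerate}
\end{prop}
\begin{proof}
Since $\Op$ is countable, we can shrink each $R_n$ to a comeagre set which avoids all the sets $E$ of Lemma \ref{flip} with $\tau,\tau' \in \Op$, and on which all the maps $x \mapsto \tau(x)$ with $\tau \in \Op$ are continuous. By the Kuratowski--Ulam theorem there is $A \in R_0$ such that $\{\bar g \in G^n : (A,\bar g) \in R_n\}$ is comeagre for every $n \geq 1$. Let $V$ be obtained by applying Theorem \ref{mycielski} to these sets. Then (1) holds.

For (2), let $u,v,a,b$ be as in $(\star)$, and let $Y \in \X_a$ and $Y' \in \X_b$. List $a \cup b \cup \{u,v\}$ without repetition as $\bar v = (v_1,\ldots,v_n)$, with $u = v_i$ and $v = v_j$, and put $x = (A,\bar v)$. After adding dummy variables we have $Y = \tau(x)$ and $Y' = \tau'(x)$, where $\tau \in \Op$ does not depend on its $j$th argument and $\tau' \in \Op$ does not depend on its $i$th. Since $x \in R_n$, the pair $(Y,Y')$ does not respect $(F_u,F_v)$.

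For (3), it suffices to see that $F_u \neq F_v$ whenever $u \neq v$. If the two matrices were equal, every link between them would have $e = 0$. Then the pair $(\emptyset,\emptyset) \in \X_\emptyset \times \X_\emptyset$ would respect them, contrary to (2).

The continuity in (4) follows from (1) and the choice of $R_n$. The set $(V)^n$ is open in the $\sigma$-compact metrizable space $V^n$, so it is $\sigma$-compact. Hence $\X_V$ is a countable union of continuous images of $\sigma$-compact sets.
\end{proof}

\subsection{Discussion}

At this point Scott's problem is solved. Take $\Op$ to be the least clone and $R_n = \Omega_n$. By Theorems \ref{KN} and \ref{obstruction}, the Scott set $\X_W$ is the standard system of a model of $\PA$ \emph{if and only if} $|W| \leq \aleph_1$. Since $|V| = 2^{\aleph_0}$, there is a counterexample as soon as $\CH$ fails.

\section{Full comprehension}

In this section we show that, for a suitable clone, the sets $\X_W$ are models of $\Ztwo$. The proof is a symmetric forcing argument, which we present in terms of open sets.

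\subsection{The interpretation}

An \emph{$n$-sentence} is a sentence of second-order arithmetic in which $n$-ary operations may occur as set parameters. We take $\lnot$, $\land$ and the two existential quantifiers as primitive, and the atomic formulas are of the forms $s = t$, $s < t$ and $t \in X$. For $x \in \Omega_n$, let $\varphi[x]$ be the result of replacing each parameter $\tau$ in $\varphi$ by the set $\tau(x)$. By adding dummy variables we can also regard an $n$-sentence as an $m$-sentence for any $m \geq n$.

\begin{dfn}
By recursion on the number of logical symbols, simultaneously for all $n$, we assign to each $n$-sentence $\varphi$ an open set $U_\varphi \subseteq \Omega_n$.
\begin{itemize}
\item[(i)] If $\varphi$ is atomic, $U_\varphi$ is the union of all open sets in which $\{x : \varphi[x] \text{ is true}\}$ is comeagre.
\item[(ii)] $U_{\lnot\varphi}$ is the complement of the closure of $U_\varphi$.
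\item[(iii)] $U_{\varphi \land \psi} = U_\varphi \cap U_\psi$.
\item[(iv)] $U_{\exists k\, \varphi(k)} = \bigcup_{k<\omega} U_{\varphi(k)}$.
\item[(v)] $U_{\exists X\, \varphi(X)}$ is the union, over all $m \geq n$ and all $m$-ary operations $\tau$, of the projections to $\Omega_n$ of the sets $U_{\varphi(\tau)} \subseteq \Omega_m$.
\end{itemize}
\end{dfn}

In case (i), the Baire property implies that $U_\varphi$ differs from $\{x : \varphi[x] \text{ is true}\}$ by a meagre set.

Call $x = (A,\bar g)$ \emph{regular} if no row of $A$ belongs to $\D$. The regular points form a comeagre Borel set. The following lemma says that, for regular $x$, membership in $U_\varphi$ depends only on the matrices $F_i(x)$.

\begin{lemma}\label{comprehension}
Let $\varphi(k)$ be a formula with one free number variable and with $n$-ary operations as parameters. There is an $n$-ary operation $\tau_\varphi$ such that
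\[
\tau_\varphi(x) = \{k : x \in U_{\varphi(k)}\} \qquad \text{for all regular } x \in \Omega_n .
\]
\end{lemma}
\begin{proof}
An element $\gamma = (D_t)_{t<\omega}$ of $\D^\omega$ acts on $\Omega_n$ by replacing each $A_t$ by $A_t \sd D_t$ and each $g_i(t)$ by $g_i(t) \sd D_t$, where $\bot \sd D_t = \bot$. Each $\gamma$ is a homeomorphism which leaves all the $F_i$ unchanged and commutes with the projections $\Omega_m \to \Omega_n$. It follows by induction on $\psi$ that every $U_\psi$ is invariant under this action.

Let $x = (A,\bar g)$ and $x' = (A',\bar g')$ be regular points with $F_i(x) = F_i(x')$ for all $i$, and suppose that $x \in U_\psi$. We claim that $x' \in U_\psi$. By regularity, $g_i(t) = \bot$ if and only if the $t$th row of $F_i(x)$ is empty, and hence if and only if $g'_i(t) = \bot$. We define $\gamma = (D_t)_t$ as follows, for a given number $N$.
\begin{itemize}
\item If $g_i(t) \neq \bot$ for some $i$, put $D_t = A_t \sd A'_t$. This equals $g_i(t) \sd g'_i(t)$ for every such $i$, so it belongs to $\D$.
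\item Otherwise, choose a finite set $D_t$ such that $A'_t \sd D_t$ agrees with $A_t$ below $N$.
\end{itemize}
Then $\gamma x'$ has the same components $\bar g$ as $x$, and its matrix agrees with $A$ in the first $N$ columns. For large $N$ we therefore have $\gamma x' \in U_\psi$, and the claim follows by invariance.

Now let $\tau_\varphi(Z_1,\ldots,Z_n)$ be the set of those $k$ for which there is a regular $x \in U_{\varphi(k)}$ with $F_i(x) = Z_i$ for all $i$. For each $k$ this is an analytic condition on $(Z_1,\ldots,Z_n)$, so $\tau_\varphi$ is an operation. By the claim it has the required property.
\end{proof}

\subsection{The model}

\begin{prop}\label{Z2}
There are a countable clone $\Op$, a matrix $A$ and a set $V$ as in Proposition \ref{generic} such that $\X_W$ is a $\beta$-model of $\Ztwo$ for every $W \subseteq V$ which is dense in $G$.
\end{prop}
\begin{proof}
By the Lindel\"of property, countably many operations $\tau$ suffice to produce the union in any instance of clause (v). Closing off in $\omega$ steps, we obtain a countable clone $\Op$ with the following two properties:
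\begin{itemize}
\item if $\varphi(k)$ has its parameters in $\Op$, then $\tau_\varphi \in \Op$;
\item if $\exists X\, \varphi(X)$ has its parameters in $\Op$, then the union in clause (v) does not change when $\tau$ is restricted to $\Op$.
\end{itemize}
Let $R_n$ be the set of regular $x \in \Omega_n$ such that, for every $n$-sentence $\varphi$ with parameters in $\Op$, the point $x$ is not on the boundary of $U_\varphi$ and, if $\varphi$ is atomic, $\varphi[x]$ is true exactly when $x \in U_\varphi$. This set is comeagre. Let $A$ and $V$ be given by Proposition \ref{generic}, and let $W \subseteq V$ be dense in $G$.

We claim that for every $n$, every $n$-sentence $\varphi$ with parameters in $\Op$, and every $x = (A,\bar v)$ with $\bar v \in (W)^n$,
\begin{equation}\label{truth}
\X_W \models \varphi[x] \quad \Longleftrightarrow \quad x \in U_\varphi .
\end{equation}
The proof is by induction on the number of logical symbols. The atomic case and the case of negation hold because $x \in R_n$. Conjunction and number quantification are immediate. It remains to consider $\exists X\, \varphi(X)$.

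Suppose that this sentence has a witness in $\X_W$. The witness can be written as $\tau(x')$, where $\tau \in \Op$ and $x' = (A,\bar v,\bar w)$ with $(\bar v,\bar w) \in (W)^m$. By the induction hypothesis $x' \in U_{\varphi(\tau)}$, and so $x \in U_{\exists X\, \varphi(X)}$.

Conversely, suppose that $x \in U_{\exists X\, \varphi(X)}$. Then for some $m$-ary $\tau \in \Op$ the open set
\[
\{\bar g \in G^{m-n} : (A,\bar v,\bar g) \in U_{\varphi(\tau)}\}
\]
is nonempty. Since $W$ is dense and $G$ has no isolated points, this set contains a tuple $\bar w$ with $(\bar v,\bar w) \in (W)^m$. By the induction hypothesis, $\tau(A,\bar v,\bar w)$ is a witness in $\X_W$. This proves (\ref{truth}).

Any finitely many elements of $\X_W$ are values of operations in $\Op$ at a single point $x = (A,\bar v)$ with $\bar v \in (W)^n$. By (\ref{truth}) and Lemma \ref{comprehension}, a set of numbers that is definable over $\X_W$ from these elements has the form $\tau_\varphi(x)$. It therefore belongs to $\X_W$, and so $\X_W \models \Ztwo$. We have already noted that $\X_W$ is a $\beta$-model.
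\end{proof}

\section{Scott's problem}

We now collect our results. From here on, $\Op$, $A$ and $V$ are as in Proposition \ref{Z2}.

\subsection{The main theorem}

\begin{thm}[Main theorem on standard systems]\label{main}
\mbox{}
\begin{enumerate}
\item There is a $\sigma$-compact $\beta$-model of $\Ztwo$ which is the standard system of a model of $\PA$ if and only if $\CH$ holds.
\item For every cardinal $\kappa$ with $\aleph_2 \leq \kappa \leq 2^{\aleph_0}$, there is a $\beta$-model of $\Ztwo$ of cardinality $\kappa$ which is not the standard system of any nonstandard model of $\ID$.
\end{enumerate}
\end{thm}
\begin{proof}
For (1), take $\X_V$. It is a $\sigma$-compact $\beta$-model of $\Ztwo$ by Propositions \ref{generic} and \ref{Z2}. If $\CH$ holds, it is a standard system by Theorem \ref{KN}. If $\CH$ fails, it has a twisted family of size $2^{\aleph_0} \geq \aleph_2$, and Theorem \ref{obstruction} applies with $I = \omega$.

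For (2), choose $W \subseteq V$ of cardinality $\kappa$ which is dense in $G$. By the same two propositions, $\X_W$ is a $\beta$-model of $\Ztwo$ of cardinality $\kappa$ with a twisted family indexed by $W$. Now apply Theorem \ref{obstruction}.
\end{proof}

\begin{cor}
The following statements are equivalent in $\ZFC$:
\begin{enumerate}
\item every Scott set is the standard system of a model of $\PA$;
\item every $\sigma$-compact $\beta$-model of $\Ztwo$ is the standard system of a nonstandard model of $\ID$;
\item $2^{\aleph_0} = \aleph_1$.
\end{enumerate}
In particular, if $\ZFC$ is consistent, Scott's problem is independent of $\ZFC$.
\end{cor}
\begin{proof}
Theorem \ref{KN} gives $(3) \Rightarrow (1)$, and $(1) \Rightarrow (2)$ is trivial. If (3) fails, then Theorem \ref{obstruction} applies to $\X_V$, so (2) fails.
\end{proof}

\subsection{Borel models}

Under $\CH$ the set $\X_V$ is a standard system, but we will show that the model cannot be Borel. Here a model is \emph{Borel} if its universe is a Borel subset of a Polish space and addition and multiplication have Borel graphs.

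We need two further results. The first, due to Harrington and Shelah, is that a Borel linear order contains no strictly monotone sequence of length $\omega_1$ (see \cite{HMS}). The second is the Jankov--von Neumann theorem, by which an analytic relation between Polish spaces has a Baire measurable uniformization \cite[Theorem 18.1]{Kechris}.

\begin{thm}
The Scott set $\X_V$ is not the standard system of any Borel model of $\PA$.
\end{thm}
\begin{proof}
Suppose that $M$ is a Borel model of $\PA$ with $\SSy(M) = \X_V$. Existentially definable relations on $M$ are analytic. So a relation is Borel whenever it and its complement are both existentially definable with parameters. This applies to the order of $M$. For each fixed $z \in M$ it also applies to the set of those $f$ whose $z$th binary digit is $1$, using $2^z$ as a parameter. We write this last relation as $z \in f$.

By the theorem of Harrington and Shelah, $M \setminus \omega$ has a coinitial sequence $(c_k)_{k<\omega}$. Fix a Cantor set $V_0 \subseteq V$. For each $v \in V_0$ there are an element $f \in M$, operations $\tau_k \in \Op$ and tuples $\bar w_k$ of distinct elements of $V$ such that
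\[
\{(t,n) \in \omega^2 : \langle t,n \rangle \in f\} = F_v
\]
and
\[
\{t \in \omega : \langle t,c_k \rangle \in f\} = \tau_k(A,\bar w_k) \qquad \text{for all } k.
\]
Give $\Op$ the discrete topology. By Proposition \ref{generic}(4), these equations define a Borel relation between $v$ and $(f,(\tau_k,\bar w_k)_k)$. We can therefore choose $f$, $\tau_k$ and $\bar w_k$ as Baire measurable functions of $v \in V_0$.

Let $Z$ be the set of pairs $(u,v) \in V_0 \times V_0$ such that $u$ occurs in $\bar w_k(v)$ for some $k$. It has the Baire property, and for each $v$ there are only countably many $u$ with $(u,v) \in Z$. By the Kuratowski--Ulam theorem $Z$ is meagre. So are its converse and the diagonal. Hence there are distinct $u,v \in V_0$ with $(u,v) \notin Z$ and $(v,u) \notin Z$.

Apply Lemma \ref{columns} to the formulas $\langle t,n \rangle \in f(u)$ and $\langle t,n \rangle \in f(v)$. For a suitable $k$, the pair
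\[
\big(\, \tau_k(u)(A,\bar w_k(u)),\ \tau_k(v)(A,\bar w_k(v)) \,\big)
\]
respects $(F_u,F_v)$. But $v$ does not occur in $\bar w_k(u)$, and $u$ does not occur in $\bar w_k(v)$. This contradicts $(\star)$.
\end{proof}

\section{Standard parts in all finite types}

In the systems of \cite{BBS}, the standard numbers of a model need not form a copy of $\omega$. With this freedom we no longer need any assumption on the continuum.

\begin{thm}\label{zfc}
There is a model $(I,\X)$ of $\ACA$ of cardinality $\aleph_2$, in which $I$ is a model of true arithmetic, such that $\X \neq \Cod(M/I)$ for every $M \models \ID$ having $I$ as a cut.
\end{thm}
\begin{proof}
Add binary predicates $F_\alpha$, for $\alpha < \omega_2$, to the language of first-order arithmetic. Let $T$ consist of true arithmetic, induction for all formulas of the extended language, and the sentences
\[
\forall \bar z\ \lnot\big(\, (\{t : \psi(t,\bar z)\},\{t : \psi'(t,\bar z)\}) \text{ respects } (F_\alpha,F_\beta) \,\big),
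\]
where $\alpha \neq \beta$, the formula $\psi$ does not contain $F_\beta$, and $\psi'$ does not contain $F_\alpha$. These are first-order sentences. Any finite subset of $T$ becomes true in $\omega$ if we interpret its predicates by distinct matrices $F_v$ with $v \in V$. This follows from $(\star)$, because each $\X_a$ is arithmetically closed.

So $T$ has a model $I$ of cardinality $\aleph_2$. Let $\X$ consist of its parametrically definable subsets. For finite $a \subseteq \omega_2$, let $\X_a$ consist of those that can be defined using only the predicates $F_\alpha$ with $\alpha \in a$. Then $(I,\X) \models \ACA$, and the axioms of $T$ say that we have a twisted family indexed by $\omega_2$. Theorem \ref{obstruction} now gives the result.
\end{proof}

Let $\epast$ be the classical system of \cite{BBS}. It is Peano arithmetic in all finite types with predicates for standardness, and its standard numbers form an initial segment closed under the arithmetical operations. We consider the existence of nonstandard numbers and the standard part principle (for which see \cite{Keisler,NS}):
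\begin{align*}
\ENS &: \quad \exists x^0\, \lnot \mathrm{st}(x), \\
\STP &: \quad \forall f^1 \leq 1\ \exists^{\mathrm{st}} g^1\ \forall^{\mathrm{st}} n^0\ f(n) = g(n).
\end{align*}
The \emph{second-order standard part} of a model is the structure $(I,\mathcal{S})$, where $I$ is the set of its standard numbers and $\mathcal{S}$ consists of the sets $\{n \in I : g(n) = 1\}$ with $g$ standard.

\begin{cor}
The model of Theorem \ref{zfc} is not the second-order standard part of any model of $\epast + \ENS + \STP$. If $\CH$ fails, the same is true of the $\beta$-model $\X_V$.
\end{cor}
\begin{proof}
Consider a model of this theory, and let $M$ be its set of objects of type $0$. Then $M \models \PA$, and by $\ENS$ the standard numbers form a cut $I$. By Theorems \ref{zfc} and \ref{main}, it suffices to show that $\mathcal{S} = \Cod(M/I)$.

Let $g$ be of type $1$ and let $c > I$. By internal induction, the set $\{n \leq c : g(n) = 1\}$ is coded by an element of $M$. Hence $\mathcal{S} \subseteq \Cod(M/I)$. Conversely, a $\Delta_0$-formula with parameters has an internal characteristic function of type $1$. By $\STP$, this function agrees on $I$ with a standard one. Hence $\Cod(M/I) \subseteq \mathcal{S}$.
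\end{proof}

The corollary remains true if we add idealization, transfer or saturation to the theory. It does not conflict with any conservation theorem, since those only need countable models. It shows that, in the presence of standard parts, conservation cannot be upgraded to the statement that every standard universe has a nonstandard enlargement with the same standard part.

\section{Conclusion and plans for future work}

Scott's characterization of standard systems is valid up to cardinality $\aleph_1$, and it fails in every larger cardinality that the continuum allows. Three questions seem natural to us.

First, if $\CH$ fails, which Scott sets are standard systems? Theorem \ref{obstruction} gives a necessary condition, but we have no reason to think that it is sufficient.

Secondly, our counterexamples satisfy full comprehension, but the proof depends on each set being defined from finitely many generators. We do not know whether a counterexample can also satisfy countable or dependent choice. This is of interest because choice and saturation principles are closely related in nonstandard arithmetic \cite{BBS2}.

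Finally, the analogue of Scott's problem has a positive answer for real closed fields and Presburger arithmetic \cite{DKLM}. Our argument uses little more than a linear order with overspill and the coding of binary relations. It would be good to know exactly which theories it applies to.

\end{document}
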